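# The exact percolation probability of infinite Boltzmann planar maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the probability that the root lies in an infinite cluster for mixed site–bond percolation on every critical Boltzmann planar map, in the half-plane and in the plane. The face weights need not be bipartite or regularly varying. The two geometries have the same explicit critical curve, and there is no percolation on it. The exponent $\beta$ is $1$ in the half-plane and $1/2$ in the plane.

## 1. Introduction

### Previous results

Angel and Curien [AC] proved that the bond and face thresholds of uniform half-planar triangulations and quadrangulations are $\delta/(2+\delta)$ and $(2+\delta)/(2+2\delta)$. Here $\delta$ is the mean number of edges swallowed in a peeling step. The strongest related results known to me are the following.

- **Half-plane thresholds.** Richier [R] found the site threshold $5/9$ for quadrangulations. Budd and Curien [BC, Theorem 2] give the site, bond and face thresholds for all dilute critical *bipartite* Boltzmann maps. They expect an extension to non-bipartite maps.
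- **Plane thresholds.** Angel [A1] treated site percolation on the uniform infinite planar triangulation (UIPT). Ménard and Nolin [MN] treated site and bond percolation on the uniform infinite planar map, and bond percolation on the uniform infinite planar quadrangulation (UIPQ). For bond percolation on other finite and infinite maps, see [BCM, CR, C].
- **Percolation probabilities.** Exact formulas were given for site percolation on triangulations, by [AC] in the half-plane ($\beta=1$) and by Ménard [M] in the plane ($\beta=1/2$). Ménard notes that the relation between these exponents "remains quite mysterious".

### Setting

Maps are planar, and loops and multiple edges are allowed. A *disk* of perimeter $\ell$ is a finite map with a distinguished outer face of degree $\ell$, rooted at a corner of that face.

Fix weights $q_k\ge0$, $k\ge1$, with $q_k>0$ for some $k\ge3$. A disk has weight $\prod q_{\deg f}$, the product being over inner faces. Let $W_\ell$ be the total weight of disks of perimeter $\ell$, with $W_0=1$. We assume only that $\mathbf q$ is admissible and critical (see §2). There are two infinite maps:

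- the map of the plane $\mathbf M$, the local limit of large rooted Boltzmann maps;
- the map of the half-plane $\mathbf M^+$, the local limit of Boltzmann disks of large perimeter.

The function $W(z)=\sum_{\ell\ge0}W_\ell z^{-\ell-1}$ extends analytically off a cut $[c_-,c_+]$. Put
$$c=c_+,\qquad g=-W'(c)=\sum_{j\ge0}(j+1)W_jc^{-j-2}\in(0,\infty].$$

Open each vertex with probability $s\in(0,1]$ and each edge with probability $b\in(0,1]$, independently. Clusters are the components of the graph formed by the open vertices and the open edges between them. Define
$$t=\frac{1-b}b,\qquad \Phi(z)=z+tW(z)-\frac{1-s}{W(z)},\qquad \gamma_+=\inf_{z>c_+}\Phi(z),\qquad \gamma_-=\sup_{z<c_-}\Phi(z),$$
$$\Delta=\lim_{z\downarrow c}\Phi'(z)=1-g\Big(\frac{1-b}{b}+\frac{1-s}{W(c)^2}\Big),\qquad \Delta^+=\max(\Delta,0),$$
with the convention $\infty\cdot0=0$. Probabilities are over both the map and the percolation.

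### Results

**Theorem 1.** *For every admissible critical $\mathbf q$ and all $s,b\in(0,1]$:*

*(a) The root vertex of $\mathbf M^+$ lies in an infinite cluster with probability $\Delta^+$.*

*(b) The root edge of $\mathbf M$ lies in an infinite cluster with probability*
$$\theta(s,b)=b\,\sqrt{\Delta^+}\;\sqrt{\frac{\gamma_+-\gamma_-}{c_+-c_-}}\;\frac{3\gamma_++\gamma_-}{3c_++c_-}.$$
*For bipartite $\mathbf q$ and $\Delta\ge0$, this equals $b\sqrt\Delta\,(\Phi(c)/c)^{3/2}$.*

*(c) Each of $\mathbf M$ and $\mathbf M^+$ almost surely has an infinite cluster if $\Delta>0$, and almost surely has none if $\Delta\le0$.*

For example, on the UIPQ,
$$\theta(s,1)=\frac{\sqrt{9s-5}\,(3s+1)^{3/2}}{16}\quad(s\ge\tfrac59),\qquad 
\theta(1,b)=\frac{\sqrt{3b-1}\,(5b+1)^{3/2}}{12\sqrt3\,b}\quad(b\ge\tfrac13).$$

The face threshold of [AC] also extends to a critical curve.

**Theorem 2.** *Assume $g<\infty$. Open the inner faces of $\mathbf M^+$ with probability $p>0$ and its edges with probability $b>0$, independently. Join two open faces when they share an open edge. Almost surely, there is an infinite cluster if and only if $b\,(p(1+2g)-g)>1$.*

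For triangulations and quadrangulations, $2g=\delta$. The formulas of [AC] are then the endpoints $s=1$ in Theorem 1(c) and $b=1$ in Theorem 2. Section 5 explains the passage to simple boundaries.

To my knowledge, the following are new:

- the formula for $\theta$, in every model other than site percolation on the UIPT;
- the site–bond critical curve, even for triangulations;
- the equality of plane and half-plane thresholds in this generality, including the site threshold $5/9$ of the UIPQ;
- the square-root relation between (a) and (b), which gives $\beta=1/2$ whenever $g<\infty$, even for heavy-tailed face degrees.

I do not treat face percolation in the plane, or loopless triangulations.

## 2. Background

### 2.1 Enumeration

In this subsection we also allow a weight $u>0$ per vertex. A *cylinder* is a disk with a second distinguished face, which is rooted and carries no weight. Let $C_{\ell,k}$ be the total weight of cylinders with outer degree $\ell$ and second degree $k$.

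We use the following standard formulas [BDG, BG; see also Bo, Chapter 2]. There are power series $S$ and $R=\rho^2$ in $u$ and $\mathbf q$, with nonnegative coefficients, such that, writing
$$P_\ell(h)=[y^h]\,(S+\rho y+\rho/y)^\ell,$$
we have
$$S=\sum_kq_kP_{k-1}(0),\qquad R=u+\rho\sum_kq_kP_{k-1}(1),\tag{1}$$
$$\partial_uW_\ell=P_\ell(0),\qquad C_{\ell,k}=\sum_{h\ge1}h\,P_\ell(h)P_k(h).\tag{2}$$

The weights are *admissible* if $\partial_uW_2<\infty$. Then $S$ and $\rho$ are finite, and we set $c_\pm=S\pm2\rho$. A weight per edge can be absorbed into the face weights and a common rescaling of $S$ and $\rho$. So (2) and its consequences below also hold with an edge weight.

The next lemma is the classical one-cut lemma, in the form we need.

**Lemma 3.** *For admissible weights, $W(z)=\int\mu(dy)/(z-y)$, where $\mu$ is a finite positive measure with support $[c_-,c_+]$.*

*Proof.* Let the vertex weight vary in $(0,u)$, and put $\alpha_i=\sum_{k\ge2}(k-1)q_kP_{k-2}(i)$. Differentiating (1) gives
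$$S'=\alpha_0S'+\alpha_1R'/\rho,\qquad R'=1+\rho\alpha_1S'+\alpha_0R'.$$
Hence $(1-\alpha_0\mp\alpha_1)\,c_\pm'=\pm1/\rho$. Since $c_+'>0$, we get $1-\alpha_0-\alpha_1>0$, and therefore $c_-'<0$. So the intervals $[c_-,c_+]$ increase continuously with the vertex weight.

Now $P_\ell(0)$ is the $\ell$-th moment of the arcsine law on $[c_-,c_+]$. By (2), we may take $\mu$ to be the integral of these laws over vertex weights in $(0,u)$. ∎

We have $S=0$ exactly when the weights are bipartite. Put $d=2$ in that case and $d=1$ otherwise. In the rest of this subsection and in §4, the indices $h,k,\ell,m$ range over positive multiples of $d$.

The number $c_+^{-k}P_k(h)$ is the probability that a symmetric walk with steps in $\{-1,0,1\}$ is at $h$ at time $k$. The local limit theorem gives $P_k(h)/P_k(0)\to1$ as $k\to\infty$. Hence
$$\frac{C_{\ell,k}}{P_k(0)}\longrightarrow H_\ell:=\sum_hhP_\ell(h),\qquad H_2=2\rho(S+\rho).\tag{3}$$

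For $z>c_+$, define $\omega(z)\in(0,1)$ by $z=S+\rho(\omega+1/\omega)$. Lagrange inversion gives
$$\sum_\ell\frac{hP_\ell(h)}{\ell}z^{-\ell}=\omega(z)^h.\tag{4}$$
Since $z-c_+=\rho(1-\omega)^2/\omega$, we also have
$$1-\omega(z)\sim\sqrt{(z-c_+)/\rho}\qquad(z\downarrow c_+).\tag{5}$$

### 2.2 The infinite maps

Now let $u=1$. For admissible $\mathbf q$, the numbers
$$\nu(k-2)=q_kc^{k-2}\quad(k\ge1),\qquad \nu(-j-2)=2W_jc^{-j-2}\quad(j\ge0)$$
form a probability distribution. In particular $W(c)<\infty$. The sequence $\mathbf q$ is *critical* if and only if the $\nu$-walk oscillates [Bu, §3]. If moreover $g<\infty$, then $\nu$ has mean zero.

Consider a map with an outer face and a *target*, which is either its unique end or a marked face. To *peel* a boundary edge is to delete it. If the edge borders an inner face, that face merges with the outer face, and we record its degree. Otherwise the edge is a bridge, and we record and discard the side that does not contain the target.

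**The plane** [St; Bu, §5]. The map $\mathbf M$ is one-ended, with finite vertex and face degrees. Let $\mathbf M_2$ be obtained by doubling its root edge, which creates an outer face of degree 2. Peel $\mathbf M_2$, choosing each edge as a function of the previous outcomes. Consider a sequence of outcomes that removes inner faces with product of weights $w$ and leaves perimeter $\ell$. It has probability
$$w\,H_\ell/H_2.\tag{6}$$
In the notation of [Bu], $H_\ell=\rho c^{\ell-1}h^{(1)}_r(\ell)$.

**The half-plane.** Index the boundary corners by $\mathbb Z$ from left to right. Let $v_i$ be the vertex at corner $i$, and let $e_i$ be the edge between corners $i-1$ and $i$. Vertices and edges may repeat. The root vertex is $v_0$.

The map $\mathbf M^+$ is locally finite, one-ended and invariant in law under shifts. Peeling $e_0$ has the following outcomes.

- $(\mathsf F_k)$: $e_0$ borders an inner face of degree $k$. This has probability $q_kc^{k-2}$.
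- $(\mathsf L_j)$: $e_0=e_{-j-1}$ is a bridge cutting off a disk of perimeter $j$ on the left. This has probability $W_jc^{-j-2}$.
- $(\mathsf R_j)$: $e_0=e_{j+1}$ is a bridge cutting off a disk of perimeter $j$ on the right. This has probability $W_jc^{-j-2}$.

Given the outcome, the remaining map is a copy of $\mathbf M^+$.

This construction is in [C] for bipartite weights, and it works in general. Indeed, Lemma 3 gives $W_{\ell+j}/W_\ell\to c^j$ along multiples of $d$. So the peeling probabilities in a large disk converge to the numbers above, which sum to one. Peeling repeatedly on the left of a corner removes its vertex at the first outcome of type $\mathsf R$. Treating the corners in turn therefore reveals every ball in finite time.

We need two further properties.

**(P1)** For a disk $\mathfrak d$ of perimeter $j\ge1$ and weight $w$, the probability that $v_0=v_j$ and that the piece between corners $0$ and $j$ is $\mathfrak d$ equals $wc^{-j}$. Given this event, removing the piece leaves a copy of $\mathbf M^+$.

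This is the limit of the same statement for disks, where the probability is $wW_{\ell-j}/W_\ell$. By one-endedness, such a piece is always finite.

**(P2)** Given that $v_i\ne v_0$ for all $i\ge1$, the infinite component of $\mathbf M^+\setminus v_0$, rooted at corner $1$, is a copy of $\mathbf M^+$.

To see this, peel on the left of corner $0$ until some outcome $\mathsf R_j$ occurs. Until then, $v_0,e_1,e_2,\dots$ are unchanged, and every peeled edge is incident to $v_0$. The last step discards $v_0=v_j$, so $j$ is the last index with $v_j=v_0$. What remains is the infinite component of $\mathbf M^+\setminus v_0$. It is a copy of $\mathbf M^+$ independent of $j$. Now condition on $j=0$.

## 3. The cluster of an open boundary

Call the boundary *open* if all its vertices and edges are open. For a disk or cylinder of outer perimeter $\ell$, multiply its weight by $b^{-\ell}$ and by the probability that its outer boundary is open. Let $\tilde W_\ell$ and $A_{\ell,k}$ be the resulting totals for disks and cylinders. Put $\tilde W(x)=\sum_{\ell\ge0}\tilde W_\ell x^{-\ell-1}$.

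We decompose these maps in two ways.

### 3.1 Decomposition along the cluster

This is the gasket decomposition of [BBG, BCM, CR]. Cylinder formulas were used to study finite clusters in [M].

Let $\mathfrak c$ be the cluster of the open boundary. Cut along it. Each inner face of $\mathfrak c$ of degree $m$ is filled by a disk whose boundary is a simple $m$-cycle. The only constraint is that no inner edge of this disk that touches the cycle is open with both endpoints open. These constraints are independent for different faces.

Let $r_m$ be the total weight of fillings, each multiplied by the probability of its constraint given that the cycle is open. Define $r_{m,k}$ in the same way for fillings that contain a second distinguished face of degree $k$.

If $\mathfrak c$ has $V$ vertices and $E$ edges, its contribution to $\tilde W_\ell$ is
$$b^{E-\ell}s^V\prod_f r_{\deg f}=s^Vb^{-E}\prod_f b^{\deg f}r_{\deg f},$$
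because $2E=\ell+\sum_f\deg f$. So $\tilde W_\ell$ is the disk partition function of a model with vertex weight $s$, edge weight $1/b$ and face weights $b^mr_m$. We mark all quantities of this model with a tilde.

This model is admissible, since a cluster has no more vertices than the map containing it. It has the same $d$, since $\tilde W_1>0$ if and only if $W_1>0$.

For a cylinder, distinguish the face of $\mathfrak c$ that contains the second face. This gives
$$A_{\ell,k}=\sum_m\lambda_{m,k}\,\tilde C_{\ell,m},\qquad \lambda_{m,k}=b^mr_{m,k}/m\ge0.\tag{7}$$
We will not need the values of $r_m$ or $\lambda_{m,k}$.

### 3.2 Decomposition at pinch points

**Lemma 4.** *As formal series in $1/z$,*
$$\tilde W(\Phi(z))=W(z),\tag{8}$$
$$\sum_{\ell\ge1}\frac{A_{\ell,k}}\ell\,\Phi(z)^{-\ell}=\sum_{\ell\ge1}\frac{C_{\ell,k}}\ell\,z^{-\ell}.\tag{9}$$

*Proof.* We use the classical decomposition into pieces with simple boundary; see [BGF]. Split a disk at every vertex that its boundary visits more than once. Each resulting *block* is a single edge or a disk bounded by a simple cycle.

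A disk with at least one edge consists of the block containing its first boundary edge, with an arbitrary disk attached at each outer corner of that block. Let $K$ be the generating function, by perimeter, of disks bounded by a simple cycle. Then
$$zW(z)=1+W(z)^2+K(W(z)),$$
$$x\tilde W(x)=s+b^{-1}\tilde W(x)^2+K(\tilde W(x)).$$
In the second line, an edge of the cycle has factor $b\cdot b^{-1}=1$, and a single-edge block has factor $b\cdot b^{-2}$. The boundary vertices of the block receive their factors $s$ in the attached disks.

Let $x=x(z)$ be the formal solution of $\tilde W(x)=W(z)$. Subtracting the two equations gives $(x-z)W=s-1+tW^2$. Thus $x=\Phi(z)$, which is (8).

A cylinder has no symmetries once its second face is rooted. So dividing by $\ell$ amounts to forgetting the outer root. Decompose around the block that contains the second face, and let $K_k$ be the generating function of such blocks by outer perimeter. The same weighting gives
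$$\sum_\ell C_{\ell,k}z^{-\ell}/\ell=K_k(W(z)),\qquad \sum_\ell A_{\ell,k}x^{-\ell}/\ell=K_k(\tilde W(x)).$$
Now (9) follows from (8). ∎

For $s=1$, identity (8) is the subordination relation for free convolution with a semicircle law. The next argument is in the spirit of [Bi].

Let $z_+=\inf\{z>c:\Phi'(z)>0\}$.

**Lemma 5.** *The function $\Phi$ is an increasing bijection from $(z_+,\infty)$ to $(\gamma_+,\infty)$. We have $z_+=c$ if and only if $\Delta\ge0$. Moreover, $\tilde c_\pm=\gamma_\pm$.*

*Proof.* On $(c,\infty)$, Lemma 3 gives $W''>0$, and the Cauchy–Schwarz inequality gives $2W'^2<WW''$. So $W$ and $-1/W$ are strictly convex. Hence $\Phi$ is strictly convex or is the identity, and $\Phi'(\infty)=s>0$. This proves the first two claims.

By Stieltjes inversion, the transform of a positive measure cannot be continued analytically through an endpoint of its support. By (8), $W\circ\Phi^{-1}$ continues $\tilde W$ along $(\gamma_+,\infty)$. Lemma 3 for the tilde model therefore gives $\tilde c_+\le\gamma_+$.

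Suppose that $\tilde c_+<\gamma_+$. Then
$$\Psi(x)=x-t\tilde W(x)+(1-s)/\tilde W(x)$$
is analytic at $\gamma_+$, with $\Psi'(\gamma_+)\ge1$. By (8), $\Psi(\Phi(z))=z$ for $z>z_+$. If $z_+>c$, this contradicts $\Phi'(z_+)=0$. If $z_+=c$, then $\tilde W\circ\Psi^{-1}$ continues $W$ through $c$, which contradicts Lemma 3. So $\tilde c_+=\gamma_+$.

Replacing both measures by their mirror images preserves (8). The same argument then gives $\tilde c_-=\gamma_-$. ∎

## 4. Proof of Theorem 1 in the plane

The idea is that the weight of configurations with an infinite cluster is a constant multiple of $\tilde H_\ell$. We then read off the constant from the singularity of (9).

### Step 1. Approximation by cylinders

Peel $\mathbf M_2$, always choosing the boundary side that has been on the boundary longest, with a fixed rule for ties. Faces are finite and the dual map is connected, so every edge is eventually removed. By local finiteness, every ball around the root is eventually disjoint from the remaining map.

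Apply the same rule to a Boltzmann cylinder with degrees $(2,k)$, with the second face as target. The sequence of outcomes in (6) now has probability $wC_{\ell,k}/C_{2,k}$. By (3), this tends to $wH_\ell/H_2$ as $k\to\infty$. By Scheffé's lemma, the first $n$ outcomes converge in total variation for every $n$. Hence every ball converges in law, jointly with the face of that ball which contains the target.

Fix a finite disk $\mathfrak c$ of perimeter 2 and an inner face $f$ of degree $m$. Consider the event that the boundary is open, its cluster is $\mathfrak c$, and the target lies in $f$. In the cylinder, it has probability
$$b^2\,m\,\tilde w(\mathfrak c,f)\,\lambda_{m,k}/C_{2,k},$$
where $\tilde w(\mathfrak c,f)$ is the tilde weight with $f$ unweighted. This converges to the probability of the same event in $\mathbf M_2$.

Since $\tilde C_{2,m}>0$, some such pair has positive weight. So the limit
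$$\lambda_m=\lim_k\lambda_{m,k}/P_k(0)$$
exists and is finite. By (9), each $A_{\ell,k}$ is a fixed finite linear combination of the $C_{j,k}$. So $A_\ell=\lim_kA_{\ell,k}/P_k(0)$ also exists. By (3) and (4),
$$\sum_\ell\frac{A_\ell}\ell\,\Phi(z)^{-\ell}=\sum_h\omega(z)^h\tag{10}$$
as formal series.

Put $F_\ell=\sum_m\lambda_m\tilde C_{\ell,m}$. Fatou's lemma and (7) give $F_\ell\le A_\ell$.

The boundary of $\mathbf M_2$ is open with probability $b^2A_2/H_2$. Summing over $(\mathfrak c,f)$ shows that it is open with a finite cluster with probability $b^2F_2/H_2$. It is open with an infinite cluster with probability $b\theta$, because both copies of the root edge must be open. Therefore
$$\theta=b\,(A_2-F_2)/H_2.\tag{11}$$

### Step 2. The infinite-cluster term

For every $N$, (7) gives
$$A_\ell-\sum_{m\le N}\lambda_m\tilde C_{\ell,m}=\lim_k\frac1{P_k(0)}\sum_{m>N}\lambda_{m,k}\tilde C_{\ell,m}.$$
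By (3) for the tilde model, $\tilde C_{\ell,m}/\tilde C_{2,m}\to\tilde H_\ell/\tilde H_2$ as $m\to\infty$. All terms are nonnegative. So the right side equals $\tilde H_\ell/\tilde H_2+o(1)$ times its value for $\ell=2$, as $N\to\infty$. Hence
$$A_\ell-F_\ell=\Theta\tilde H_\ell\quad\text{for all }\ell,\qquad\text{where }\Theta=(A_2-F_2)/\tilde H_2.\tag{12}$$

### Step 3. The finite-cluster term

By (2),
$$F_\ell=\sum_hh\tilde P_\ell(h)\,\phi_h,\qquad \phi_h=\sum_m\lambda_m\tilde P_m(h).$$
Each $\phi_h$ is finite, since $h\tilde\rho^{\,h}\phi_h\le F_h$.

We have $\tilde P_m(h+2)\le\tilde P_m(h)$, by conditioning on the number of nonzero steps and using the unimodality of binomial coefficients. Also $\tilde P_m(h)=0$ for $h>m$. Dominated convergence along each parity class gives $\phi_h\to0$.

### Step 4. Matching the singularities

By (12) and (4), for $x>\tilde c_+=\gamma_+$,
$$\sum_\ell\frac{A_\ell}\ell x^{-\ell}=\sum_h(\Theta+\phi_h)\,\tilde\omega(x)^h<\infty.$$
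So (10) holds numerically for large $z$. By Lemma 5 and analytic continuation,
$$\sum_h(\Theta+\phi_h)\,\tilde\omega(\Phi(z))^h=\sum_h\omega(z)^h\qquad(z>z_+).$$
Let $z\downarrow z_+$. Then $\tilde\omega(\Phi(z))\uparrow1$. Since $\phi_h\to0$,
$$\Theta=\lim_{z\downarrow z_+}\frac{\sum_h\omega(z)^h}{\sum_h\tilde\omega(\Phi(z))^h}.$$

If $\Delta<0$, then $z_+>c$. The numerator stays bounded, so $\Theta=0$.

If $\Delta\ge0$, then $z_+=c$ and $\gamma_+=\Phi(c)$. By (5),
$$\Theta=\lim_{z\downarrow c}\frac{1-\tilde\omega(\Phi(z))}{1-\omega(z)}=\lim_{z\downarrow c}\sqrt{\frac\rho{\tilde\rho}\cdot\frac{\Phi(z)-\Phi(c)}{z-c}}=\sqrt{\frac{\rho\,\Delta}{\tilde\rho}}.$$

In both cases, (11), (12) and (3) give
$$\theta=b\,\Theta\,\frac{\tilde H_2}{H_2}=b\sqrt{\Delta^+}\,\sqrt{\frac{\tilde\rho}\rho}\;\frac{\tilde S+\tilde\rho}{S+\rho}.$$
We have $4\rho=c_+-c_-$ and $4(S+\rho)=3c_++c_-$, and likewise with tildes. Lemma 5 now gives (b). In the bipartite case, $c_-=-c_+$ and $\gamma_-=-\gamma_+$, which gives the simpler form.

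The factor multiplying $\sqrt{\Delta^+}$ is positive. It is also continuous, because $\gamma_\pm$ are finite extrema of affine functions of $(t,s)$. This justifies the statement that $\beta=1/2$.

### Step 5. Almost sure statements

If an infinite cluster exists with positive probability, then opening a finite path shows that $\theta>0$. So there is none when $\Delta\le0$.

Let $\Delta>0$. We may assume $(s,b)\ne(1,1)$. Then $g<\infty$, so the $\nu$-walk is centred and recurrent.

Removing finitely many edges and vertices does not affect the existence of an infinite cluster. Reveal the first $n$ peeling outcomes and the states of the removed edges and vertices. By (6), the conditional probability that an infinite cluster exists is a function $\psi(\ell)$ of the current perimeter. Again by (6), $\psi(\ell)c^{-\ell}H_\ell$ is harmonic for the $\nu$-walk killed on leaving the positive integers. So is $c^{-\ell}H_\ell$.

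For an irreducible recurrent walk on $d\mathbb Z$ killed in this way, the nonnegative harmonic function is unique up to a constant [Sp, E27.3; D]. Hence $\psi$ is constant. By Lévy's zero–one law it equals $0$ or $1$. Since $\theta>0$, it equals $1$. ∎

## 5. The half-plane

As in [AC], we reveal the state of an edge only when it is needed. As in [R], we remove a closed vertex by peeling around it.

### Proof of Theorem 1(a), and of (c) for $\mathbf M^+$

For $n\ge0$, override the sampled states by forcing $v_0,\dots,v_n$ and $e_1,\dots,e_n$ to be open. Let $\mathcal C_n$ be the resulting cluster of $v_0$. Put $\mathcal C_n=\varnothing$ for $n<0$.

We show that deleting a finite part of $\mathcal C_n$ leaves a copy of $\mathcal C_{n+\xi}$, for a random $\xi$ whose law does not depend on $n$. Inspect the sampled state of $e_0$. If it is open, also inspect the sampled state of $v_{-1}$.

**Case 1: both are open** (probability $bs$). The forced segment extends one step to the left, so $\xi=1$.

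**Case 2: $e_0$ is closed** (probability $1-b$). Peel it.

- On $\mathsf F_k$ or $\mathsf L_j$, the edge is not forced and the forced segment is unchanged. So $\xi=0$.
- On $\mathsf R_j$, put $\xi=-j-1$. If $j+1\le n$, the bridge is forced, and the forced corners $j+1,\dots,n$ remain. Otherwise the bridge is closed and cuts off the whole cluster, which agrees with $n+\xi<0$.

**Case 3: $e_0$ is open and $v_{-1}$ is closed** (probability $b(1-s)$). Let $J=\inf\{j\ge1:v_{j-1}=v_{-1}\}$.

- If $J=\infty$, then $v_{-1}$ is not forced. Delete it and apply (P2). So $\xi=0$.
- If $J<\infty$, put $\xi=1-J$. If $J\le n+1$, then $v_{-1}$ is forced. Remove the piece between corners $-1$ and $J-1$ and apply (P1). The forced corners $J-1,\dots,n$ remain. If $J>n+1$, the closed vertex $v_{-1}$ cuts off the whole cluster, which agrees with $n+\xi<0$.

In each case where the cluster continues, every inspected element has been removed or is now forced. The other states are still independent, with their original laws. This proves the claim.

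Let $I_j$ be the total weight of disks of perimeter $j\ge1$ whose root vertex has only one outer corner. By (P1), $\mathbb P(J=j)=I_jc^{-j}$. Every disk is a sequence of such disks, so
$$1/W(z)=z-\sum_{j\ge1} I_jz^{1-j}.$$
Differentiating and letting $z\downarrow c$ gives $\sum_j(j-1)I_jc^{-j}=g/W(c)^2-1$. Therefore
$$\mathbb E\xi=bs-(1-b)g-b(1-s)\Big(\frac g{W(c)^2}-1\Big)=b\Delta.$$

Let $\sigma(n)$ be the probability that the $\xi$-walk started from $n$ never becomes negative. Let $\pi(n)$ be the probability that $\mathcal C_n$ is infinite. The claim gives $\pi(n)=\mathbb E\pi(n+\xi)$ for $n\ge0$. Iterating gives $\pi\le\sigma$.

Conversely, let $\pi_N(n)$ be the probability that $\mathcal C_n$ has at least $N$ edges. Then $\pi_N(n)\ge\mathbb E\pi_N(n+\xi)$ for $n\ge0$, and $\pi_N(n)=1$ for $n\ge2N$. A walk that never becomes negative is almost surely unbounded. Optional stopping gives $\pi_N\ge\sigma$. Letting $N\to\infty$, we conclude that $\pi=\sigma$.

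If $\Delta\le0$, then $\sigma=0$. There is then no infinite cluster, as in Step 5.

Suppose $\Delta>0$. Since $\xi\le1$, the ballot theorem says that the walk started from $0$ is strictly positive at all later times with probability $\mathbb E\xi$. Thus $bs\,\sigma(0)=b\Delta$. The root vertex therefore lies in an infinite cluster with probability $s\,\pi(0)=\Delta$.

Finally, $\pi(n)\to1$ as $n\to\infty$, and forcing finitely many states does not affect the existence of an infinite cluster. So one exists almost surely. ∎

### Proof of Theorem 2

For $n\ge1$, let $\mathcal D_n$ be the union of the clusters of those open inner faces that border an open edge among $e_0,\dots,e_{n-1}$. Put $\mathcal D_n=\varnothing$ for $n\le0$.

Inspect $e_0$. If it is open, peel it and inspect any face that is revealed. Up to a finite set of faces, $\mathcal D_n$ becomes a copy of $\mathcal D_{n+\xi}$, where:

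- $\xi=k-2$ if $e_0$ is open and an open face of degree $k$ is revealed;
- $\xi=-j-2$ if $e_0$ is open and $\mathsf R_j$ occurs;
- $\xi=-1$ otherwise.

A closed $e_0$ plays no further role, because a boundary edge never separates two inner faces.

Iterate. If the resulting walk reaches a nonpositive value, then $\mathcal D_n$ is finite. Otherwise the walk makes infinitely many steps of the first kind, and $\mathcal D_n$ is infinite.

Since $\nu$ has mass one and mean zero, $\sum_k(k-1)q_kc^{k-2}=1+2g$. Hence
$$\mathbb E\xi=-1+bp(1+2g)-bg.$$
If this is positive, $\mathcal D_n$ is infinite with probability tending to one, and it is a union of at most $n$ clusters. Otherwise $\mathcal D_n$ and all its shifts are almost surely finite. Opening a finite dual path then excludes any infinite cluster. ∎

### Simple boundaries

Suppose $g<\infty$. By (P1), the expected number of pairs $i\le0\le j$ with $v_i=v_j$ is $c^2g<\infty$. So $\mathbf M^+$ consists of one infinite block with simple boundary, with a finite disk attached at each of its boundary vertices. These disks do not affect the existence of an infinite cluster. Theorems 1(c) and 2 therefore hold for the infinite block.

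In a finite Boltzmann disk, a block of given perimeter is a Boltzmann disk with simple boundary. The infinite block is thus the large-perimeter limit of such disks. This is the half-plane map used in [AC] and [BC]; see also [A2].

## 6. Examples

**Quadrangulations.** Here $q_4=1/12$, $S=0$, $\rho^2=2$ and $W=(\omega-\omega^3/3)/\rho$. So $g=1/2$ and $W(c)^2=2/9$. The critical curve is $b(9s-3)=2$, and above it
$$\theta(s,b)=b\Big(\frac{9s-3}4-\frac1{2b}\Big)^{1/2}\Big(\frac{9s+1}{12}+\frac1{6b}\Big)^{3/2}.$$

**Triangulations.** Here $q_3=432^{-1/4}$, $\rho^2=\sqrt3$, $S=(\sqrt3-1)\rho$ and $W=(\omega-\omega^2/2)/\rho$. So $g=1/(2\sqrt3)=2W(c)^2$, and
$$\Delta=2s-1-\frac{1-b}{2\sqrt3\,b}.$$

Take $b=1$ and $s\ge1/2$. Put $\chi=\cos(\frac23\arccos\sqrt s)$, so that $4\chi^3-3\chi=2s-1$. Then
$$\Phi/\rho=\sqrt3-1+\omega+\frac s\omega-\frac{1-s}{2-\omega}.$$
The values $\gamma_+$ and $\gamma_-$ are attained at $\omega=1$ and $\omega=1-2\chi$. They are $\rho(\sqrt3+2s-1)$ and $\rho(\sqrt3-3\chi)$. Hence
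$$\sqrt3\,\theta(s,1)=\sqrt{2s-1}\,(\sqrt3-\chi^3)\chi^{3/2}+\big((2s-1)\chi\big)^{3/2}.\tag{13}$$

**Comparison with [M].** After removing its conditioning on the root, Theorem 1 in the January 2022 preprint of [M] is (13) with $s(2s-1)$ in place of the last term. The two formulas have the same exponent and leading constant at $s=1/2$, but they are not equal.

The following consistency check, which is not used in the proofs, supports (13). The slope of $\theta$ at $s=1$ should be the mean number of vertices whose closure disconnects the root edge from infinity. The partition functions of triangulations of polygons give these values:

- a proportion $r=1-\sqrt3/2$ of the edges are loops;
- a loop is outermost at its vertex with probability $1/Z$, where $Z=3\sqrt3/4$;
- a loop encloses on average $1+Z$ edges that are not incident to its vertex.

By mass transport, the mean number is $2-r+r(1+Z)/Z=\frac43+\frac4{3\sqrt3}$. This is the slope given by (13). The formula in the preprint gives $\frac43+\frac1{\sqrt3}$.
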